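# SPECTRAL GAP FOR THE CRITICAL ISING LATTICE GAS IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We prove that Kawasaki dynamics for the critical Ising model on the square lattice has dynamical exponent $15/4$, as predicted by Halperin, Hohenberg and Ma. In $\mathbf Z^2/L\mathbf Z^2$ with a particle reservoir along one column, the relaxation time is of order exactly $L^{15/4}$. In $\mathbf Z^2$ with no reservoir, the spin autocorrelation is $t^{-1/15}$ up to a logarithmic factor.

## 1. Introduction.

1.1. *Basic definitions.* A *configuration* assigns a spin $\sigma_x=\pm1$ to each site of $\mathbf Z^2$ or of the torus $\mathbf Z^2/L\mathbf Z^2$. We think of plus spins as particles. Let $\mu$ be the Gibbs measure with weights $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$ at the critical value $\beta=\frac12\log(1+\sqrt2)$. Expectations, inner products and the norm $\|\cdot\|$ refer to $L^2(\mu)$.

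Let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped, and let $\sigma^{xy}$ be $\sigma$ with the spins at $x$ and $y$ exchanged. Write $\nabla_xf(\sigma)=f(\sigma^x)-f(\sigma)$ and $\nabla_{xy}f(\sigma)=f(\sigma^{xy})-f(\sigma)$.

*Kawasaki dynamics* [8] is the Markov process that makes the moves $\sigma\to\sigma^{xy}$ for neighbors $x,y$. We allow any translation invariant, finite range rates that are reversible for $\mu$ and lie between two positive constants, such as the Metropolis rates.

On the torus, the *open* Kawasaki dynamics also flips the spins of the single column $\{x_1=0\}$, at reversible rates that lie between two positive constants. This chain is irreducible. Its *relaxation time*, or inverse spectral gap, is
$$\tau_{\rm relax}=\sup_f \operatorname{Var}(f)/\mathcal E(f),$$
where $\mathcal E$ is the Dirichlet form. The letters $c,C$ denote positive constants that may change from line to line.

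1.2. *Background, motivation and summary of results.* In a conservative system, a slowly varying linear test function gives a lower bound on the relaxation time: $L^2$ times the susceptibility, divided by the mobility. The basic question is whether this bound is tight. Lu and Yau [10] showed that it is for Kawasaki dynamics under a strong mixing condition, where the susceptibility is bounded; see also [1]. Morris [13] showed that it is for the constant rate zero range process. There the answer is $(1+\rho)^2L^2$, and the susceptibility diverges with the density $\rho$.

At a critical point the susceptibility diverges with $L$. In the planar Ising model it is of order $L^{7/4}$. Halperin, Hohenberg and Ma [6] predicted that the bound remains tight, which gives the dynamical exponent $z=4-\eta=15/4$ of "Model B" [7]. Simulations agree [15].

We know of no earlier upper bound with an explicit exponent. The closest rigorous work is that of Lubetzky and Sly [11], who proved a polynomial bound, with an unspecified exponent, for the nonconservative Glauber dynamics. In this paper we prove the prediction.

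THEOREM 1. *The open Kawasaki dynamics on $\mathbf Z^2/L\mathbf Z^2$ satisfies $cL^{15/4}\le\tau_{\rm relax}\le CL^{15/4}$.*

THEOREM 2. *Let $P_t$ be the semigroup of Kawasaki dynamics on $\mathbf Z^2$, and let $t\ge2$ and $L\ge1$. If $g$ depends only on the spins in $[-L,L]^2$, then*
$$\operatorname{Var}(P_tg)\le C\Big(\frac{L^{15/4}\log t}{t}\Big)^{1/15}\operatorname{Var}(g).$$
*Furthermore, $c\,t^{-1/15}\le\langle\sigma_0,P_t\sigma_0\rangle\le C(\log t/t)^{1/15}$.*

The lower bounds come from the classical test function argument; the upper bounds are new. We do not determine the gap on a closed torus with a fixed number of particles.

Section 2 shows that it is enough to bound the exponent of a nonconservative block dynamics by $3$. Sections 3 and 4 obtain any exponent above $23/8$. (Its true value is believed to be about $2.17$ [14].) The idea is that a function which is nearly invariant under local moves is nearly invariant under translations, and that monotonicity carries this information into domains with a boundary. The equilibrium estimates that we use are in the Appendix.

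## 2. Comparison technique.

Distances are in the sup norm. Let $\Lambda_s(x)=x+[-s,s]^2$, $\Lambda_s=\Lambda_s(0)$ and $\mathcal B_s=\{\Lambda_s(x):x\in s\mathbf Z^2\}$. Every set of diameter at most $s$ lies in a box of $\mathcal B_s$.

For a finite set $U$, let $\partial U$ be its outer vertex boundary. Let $E_U$ be conditional expectation given the spins outside $U$, and let $h_U=I-E_U$. Define
$$V_U(f)=\|h_Uf\|^2,\qquad \mathcal K_U(f)=\sum_{x\sim y\text{ in }U}\|\nabla_{xy}f\|^2,\qquad \mathcal G_U(f)=\sum_{x\in U}\|\nabla_xf\|^2 .$$

Note that $V_U$ increases with $U$, and that $E_U$ and $E_{U'}$ commute if $\operatorname{dist}(U,U')\ge2$. An inequality among these forms involving only subsets of $U$ holds under $\mu$ if and only if it holds under every boundary condition on $U$. Hence such inequalities pass between the plane and tori. We write $c_0>0$ for a lower bound on the probability of either value of a spin, given all the others.

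The following theorem is proved in Section 3.

THEOREM 3. *For each $z>23/8$ there is a constant $C_z\ge4$ with the following property. Let $\ell\ge1$ and $\lambda\ge2$ be powers of two, $L=\lambda\ell$ and $\kappa=\lceil C_z\log\lambda\rceil$. Give the box $b$ with center $x_b$ the weight $w_b=\max(e^{-|x_b|/L},\lambda^{-3/2})$. Then*
$$V_{\Lambda_L}(f)\le C_z\lambda^z\sum_{b\in\mathcal B_\ell,\ b\subset\Lambda_{\kappa L}}w_bV_b(f).$$

We use it to obtain a sharp local inequality.

THEOREM 4. *For all $\ell\ge1$ and all $f$,*
$$V_{\Lambda_\ell}(f)\le C\ell^{15/4}\big(\mathcal K_{\Lambda_{C\ell}}(f)+\ell^{-2}\mathcal G_{\Lambda_{C\ell}}(f)\big).$$

As in [2, 13], we will send particles along paths. If $\sigma_x=\sigma_y=-1$, then $\nabla_xf(\sigma)-\nabla_yf(\sigma)=\nabla_{xy}f(\sigma^y)$. So for a square $\Delta$ of side $s$, Lemma A.4 gives
$$\sum_{x,y\in\Delta}\mathbf E\big[\mathbf 1(\sigma_x=\sigma_y=-1)(\nabla_xf-\nabla_yf)^2\big]\le Cs^4\mathcal K_\Delta(f).\tag{1}$$
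Used directly, this would add $2$ to the exponent in Theorem 3. We avoid the loss by showing that the demands for particles made by different boxes are nearly orthogonal.

PROOF OF THEOREM 4. Take $z=3$, a large power of two $\lambda$, and the corresponding $\kappa$. Let $A(\ell)<\infty$ be the best constant in
$$V_{\Lambda_\ell}\le A(\ell)\big(\mathcal K_{\Lambda_{2\kappa\ell}}+\ell^{-2}\mathcal G_{\Lambda_{2\kappa\ell}}\big).$$
We will show that for all sufficiently large powers of two $\ell$,
$$A(\lambda\ell)\le\kappa^C\lambda^{18/5}A(\ell)+C_\lambda\ell^{15/4}.\tag{2}$$
Since $18/5<15/4$, we can fix $\lambda$ so that $\kappa^C\lambda^{18/5}\le\frac12\lambda^{15/4}$. Then $A(\lambda^j)\le C\lambda^{15j/4}$, and the theorem follows by monotonicity of $V_U$.

Write $L=\lambda\ell$, $A=A(\ell)$ and $\mathcal D=\mathcal K_{\Lambda_{2\kappa L}}(f)+L^{-2}\mathcal G_{\Lambda_{2\kappa L}}(f)$. Let $g$ satisfy $\|g\|=1$ and $E_{\Lambda_L}g=0$. It is enough to split $\langle g,f\rangle$ into $O(\kappa^2)$ terms, each having square at most $\mathcal D$ times an expression of the form on the right-hand side of (2).

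*Step* 1: *splitting $g$ among boxes.* Let $H=\sum w_bh_b$, summed over the boxes of Theorem 3. Solve $Hu=g$ with $E_{\Lambda_{\kappa L}}u=0$, and put $g_b=w_bh_bu$. Then $g=\sum g_b$ and $E_bg_b=0$. Since $\langle u,Hu\rangle=\langle u,g\rangle\le V_{\Lambda_L}(u)^{1/2}$, Theorem 3 gives
$$\sum_b\|g_b\|^2/w_b=\langle u,Hu\rangle\le C\lambda^3.\tag{3}$$
Lemma A.2 then gives $\|u\|\le\lambda^C$.

*Step* 2: *local flows.* Let $b^*=\Lambda_{2\kappa\ell}(x_b)$. Let $v_b$ be the function with $E_{b^*}v_b=0$ that represents $g_b$ in the bilinear form $\mathcal K_{b^*}+\ell^{-2}\mathcal G_{b^*}$. Its energy in this form is at most $A\|g_b\|^2$. Define
$$J^b_x=\ell^{-2}\,\mathbf 1(\sigma_x=-1)\Big(1+\frac{\mu(\sigma^x)}{\mu(\sigma)}\Big)\nabla_xv_b .$$
Then for every $f$,
$$\langle g_b,f\rangle=\mathcal K_{b^*}(v_b,f)+\sum_{x\in b^*}\mathbf E[J^b_x\nabla_xf],\qquad \mathcal K_{b^*}(v_b)+\ell^2\sum_x\|J_x^b\|^2\le CA\|g_b\|^2.\tag{4}$$

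The map $g_b\mapsto J^b$ is linear and acts only on the spins in $b^*$, with coefficients depending on the spins in $\partial b^*$. So it commutes with multiplication by functions of the spins outside $b^*$, and with $E_U$ when $\operatorname{dist}(U,b^*)\ge2$.

Let $S_b=\sum_xJ^b_x$ be the total demand for particles, so that $\|S_b\|^2\le C\kappa^2A\|g_b\|^2$. Put $m_b=E_{b^*}S_b$. Test (4) with $\sum_{x\in b^*}\sigma_x$ times a function of the spins outside $b^*$. Exchanges do not affect this test function, and $E_bg_b=0$, so $2m_b=E_{b^*}[g_b\sum_{x\in b}\sigma_x]$. By Lemma A.1(a) and fact (S3) of the Appendix,
$$\|m_b\|\le C\ell^{15/8}\|g_b\|.\tag{5}$$

The boxes $b^*$ overlap $O(\kappa^2)$ times. By (3) and (4), the sum of the terms $\mathcal K_{b^*}(v_b,f)$ has square at most $C\kappa^2\lambda^3A\mathcal D$. It remains to treat the flip terms. For any family of boxes, Cauchy–Schwarz gives the crude bound
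$$\Big(\sum_b\sum_x\mathbf E[J^b_x\nabla_xf]\Big)^2\le C\kappa^2\lambda^2A\,\mathcal D\sum_b\|g_b\|^2.\tag{6}$$

*Step* 3: *two uses of the crude bound.* Boxes centered outside $\Lambda_{\kappa L/2}$ have $w_b=\lambda^{-3/2}$. For them $\sum\|g_b\|^2\le C\lambda^{3/2}$, and (6) suffices.

Divide the other boxes into $(10\kappa)^2$ classes according to $x_b$ modulo $10\kappa\ell$, and fix one class. It is a rectangular grid with about $\lambda/10$ boxes on a side. The *relay* of $b$ is the box $b+(5\kappa\ell,0)$. It is disjoint from $b'^*$ for every $b'$ in the class. Let $G$ be the event that every relay has at least a fraction $c_0/2$ of minus spins.

The semigroup $e^{-tH}$ resamples each box at rate at least $\lambda^{-3/2}$. If a box is resampled one site at a time, each new spin is minus with conditional probability at least $c_0$. Hence for $t=\lambda^{8/5}$,
$$\sup e^{-tH}\mathbf 1_{G^c}\le\lambda^C\big(e^{-\lambda^{1/10}}+e^{-c\ell^2}\big).$$
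By Jensen's inequality and reversibility, $\|\mathbf 1_{G^c}e^{-tH}u\|^2$ is at most this quantity times $\|u\|^2$.

The remainder $u'=(I-e^{-tH})H^{-1}g$ satisfies $\langle u',Hu'\rangle\le t$. Since $\mathbf 1_{G^c}$ commutes with $h_b$, we obtain $\sum_b\|\mathbf 1_{G^c}g_b\|^2\le C\lambda^{8/5}$, summed over the class. So (6), applied to the functions $\mathbf 1_{G^c}g_b$, handles the contribution of $G^c$.

*Step* 4: *moving the flips to the relays.* On $G$, let $U_b$ be the average of $\nabla_yf$ over the minus sites $y$ of the relay of $b$. On $G^c$, let $U_b=0$. Let $b^\circ=\Lambda_{20\kappa\ell}(x_b)$, and let $b'$ be a neighbor of $b$ in the class. By (1),
$$\sum_{x\in b^*}\mathbf E\big[\mathbf 1_G\mathbf 1(\sigma_x=-1)(\nabla_xf-U_b)^2\big]\le\kappa^C\ell^2\mathcal K_{b^\circ}(f),\qquad \|U_b-U_{b'}\|^2\le\kappa^C\mathcal K_{b^\circ}(f).$$
Also $\|U_b\|^2\le C\ell^{-2}\mathcal G_{b^\circ}(f)$.

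By the first bound, (3) and (4), replacing $\nabla_xf$ by $U_b$ in the remaining flip terms makes an error whose square is at most $\kappa^C\lambda^3A\mathcal D$. We are left with $\mathbf E\sum_bS_bU_b$. The other two bounds give
$$\mathbf E\Big[\sum_{b\sim b'}(U_b-U_{b'})^2+\lambda^{-2}\sum_bU_b^2\Big]\le\kappa^C\mathcal D .$$

The inverse of the quadratic form in brackets is the Green function of a planar grid, with mass $\lambda^{-2}$. Its entries are $O(\log\lambda)$. Write $S_b=m_b+d_b$. Cauchy–Schwarz and (5) give
$$\Big(\mathbf E\sum_bS_bU_b\Big)^2\le\Big(C_\lambda\ell^{15/4}+\kappa^C\sum_{b,b'}|\langle d_b,d_{b'}\rangle|\Big)\mathcal D.\tag{7}$$

*Step* 5: *orthogonality.* The diagonal terms in (7) sum to at most $\kappa^C\lambda^3A$. Let $b\ne b'$ be in the class. Since $d_b=h_{b^*}S_b$, we have
$$\langle d_b,d_{b'}\rangle=\langle h_{b'^*}d_b,\,h_{b^*}d_{b'}\rangle .$$
The commutation noted in Step 2 gives $\|h_{b'^*}d_b\|\le C\kappa\sqrt A\,w_b\|h_{b'^*}h_bu\|$.

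Apply Lemma A.2 to $V_{b'^*}(h_bu)$. The boxes $e\in\mathcal B_\ell$ inside $b'^*$ have weights comparable to $w_{b'}$, so
$$\sum_{b\ne b'}|\langle d_b,d_{b'}\rangle|\le\kappa^CA\sum_{\operatorname{dist}(b,e)\ge2}w_bw_e\|h_eh_bu\|^2=\kappa^CA\sum_{\operatorname{dist}(b,e)\ge2}\langle g_b,g_e\rangle ,$$
where $b$ and $e$ now range over all the boxes in $H$.

As in Knabe's method [9], we compare the last sum with $\|Hu\|^2=1$. Each box is within distance $1$ of a bounded number of others, so the sum is at most $1+C\sum\|g_b\|^2\le C\lambda^3$. This proves (2). $\square$

PROOF OF THEOREM 1. Let $\mathcal K$ and $\mathcal G$ be the forms on the whole torus. Lemma A.2 and Theorem 4 give
$$\operatorname{Var}(f)\le CL^{15/4}\big(\mathcal K(f)+L^{-2}\mathcal G(f)\big).$$
We can flip $x$ by exchanging it with $y=(0,x_2)$, flipping $y$ and exchanging back. By Lemma A.4, $\|\nabla_xf\|^2$ is at most $C\|\nabla_yf\|^2$ plus $CL$ times the part of $\mathcal K(f)$ in the row of $x$. Summing over $x$ gives $L^{-2}\mathcal G(f)\le C\mathcal E(f)$, and the upper bound follows.

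For the lower bound, take $f=\sum_x\sigma_x\sin(\pi x_1/L)$, where $0\le x_1<L$. Then $\mathcal E(f)\le C$, while $\operatorname{Var}(f)\ge cL^{15/4}$ by (S3). $\square$

PROOF OF THEOREM 2. Let $\xi=(t/\log t)^{4/15}$, and write $\mathcal K=\mathcal K_{\mathbf Z^2}$. We claim that if $\ell\le\xi$, and $g'$ is a function of the spins in $\Lambda_{\ell+1}$ with $E_{\Lambda_\ell}g'=0$, then
$$|\langle g',f\rangle|\le C\alpha\big(\sqrt{\mathcal K(f)\log t}+t^{-1}\|f\|\big),\qquad\text{where }\alpha=\ell^{15/8}\|g'\|.\tag{8}$$

By Theorem 4, $g'$ has a representation as in (4), with $\mathcal K_{\Lambda_{C\ell}}(v)+\ell^2\sum\|J_x\|^2\le C\alpha^2$. The $J_x$ depend only on the spins in $\Lambda_{C\ell+1}$. Put $S=\sum J_x$, so that $\|S\|\le C\alpha$.

We use the relays $[s_i,2s_i)^2$ for $0\le i\le k$. Here $s_i=2^i\lceil C'\ell\sqrt{\log t}\,\rceil$, and $k$ is the first index with $s_k\ge t$. Define $G$ as before. If $C'$ is large, then $G^c$ has probability at most $t^{-4}$ given the spins in $\Lambda_{C\ell+1}$. Inserting or removing the factor $\mathbf 1_G$ below therefore costs $O(\alpha\|f\|/t)$.

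Let $U_i$ be the average of $\nabla_yf$ over the minus sites of the $i$th relay, or zero if there are none. By (1),
$$\sum_{x\in\Lambda_{C\ell}}\mathbf E\big[\mathbf 1_G\mathbf 1(\sigma_x=-1)(\nabla_xf-U_0)^2\big]\le Cs_0^2\mathcal K(f),\qquad\sum_{i<k}\|\mathbf 1_G(U_i-U_{i+1})\|^2\le C\mathcal K(f).$$
Since $k\le C\log t$, it follows that $\langle g',f\rangle$ equals $\mathbf E[SU_k]$ up to an error allowed in (8).

Let $N$ be the number of minus sites in the last relay. A change of variables gives $\mathbf E[SU_k]=\mathbf E[Sf\,\Xi]$, where
$$\Xi=\frac{\sum_yX_y-\mathbf 1(N\ge1)}{N+1},\qquad X_y=\mathbf 1(\sigma_y=1)\frac{\mu(\sigma^y)}{\mu(\sigma)}-\mathbf 1(\sigma_y=-1),$$
and $y$ ranges over that relay. We have $E_{\{y\}}X_y=0$, so the $X_y$ at distinct nonadjacent sites are orthogonal given the spins outside the relay. Hence the conditional second moment of $\Xi$ is at most $Cs_k^{-2}\le Ct^{-2}$. This proves (8).

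Now take $f=P_th$ in (8). The spectral theorem gives $\mathcal K(P_th)\le C\|h\|^2/t$, so
$$\|P_tg'\|\le C(\ell/\xi)^{15/8}\|g'\|.$$

Let $g$ be as in the theorem. We may assume that $\mathbf Eg=0$ and $L\le\xi$. By Lemma A.1(b), $\|E_{\Lambda_\ell}g\|\le C(L/\ell)^{1/8}\|g\|$ for $\ell\ge L$. Telescope $g$ along the functions $E_{\Lambda_\ell}g$ with $\ell=2^jL\le\xi$. This gives
$$\|P_tg\|\le C\|g\|\Big((L/\xi)^{1/8}+\sum_\ell(\ell/\xi)^{15/8}(L/\ell)^{1/8}\Big)\le C(L/\xi)^{1/8}\|g\|.$$
Both upper bounds follow.

For the lower bound, let $F=\sum_x(1-|x|/s)_+\sigma_x$, which has Dirichlet form $O(1)$. By translation invariance and (S3),
$$Cs^4\langle\sigma_0,P_t\sigma_0\rangle\ge\langle F,P_tF\rangle\ge cs^{15/4}-Ct.$$
Take $s$ to be a large multiple of $t^{4/15}$. $\square$

## 3. The block dynamics.

Theorem 3 reduces to the following estimate, in which the ratio of scales is fixed.

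LEMMA 5. *Fix $z>23/8$, $\delta>0$ and a negative power of two $\varepsilon$. Let $m$ be a sufficiently large power of two, and let $L$ be a power of two that is sufficiently large in terms of $m$. Put $B=\Lambda_L$ and $\Lambda=\Lambda_{10L}$. Then, for a universal constant $C$,*
$$V_B(f)\le C\sum_{b\in\mathcal B_{\varepsilon L}}V_{b\cap\Lambda}(f)+m^z\sum_{b\in\mathcal B_{L/m}}V_{b\cap\Lambda}(f)+\delta V_\Lambda(f).$$

PROOF OF THEOREM 3. Fix $z'\in(23/8,z)$. For powers of two $s\le L$, let $W_s=\sum_{b\in\mathcal B_s}e^{-|x_b|/L}V_b(f)$. Sum the translates of Lemma 5, and apply Lemma A.2 to its last term. For large $s$ we get
$$W_s\le C_1\big(W_{\varepsilon s}+m^{z'}W_{s/m}+\delta W_s\big),$$
with $C_1$ universal.

Choose $\delta$, $\varepsilon$ and then $m$ so that each of $C_1\delta$, $C_1\varepsilon^z$ and $C_1m^{z'-z}$ is at most $\frac13$. Induction on $s$ gives $W_s\le C(s/\ell)^zW_\ell$ for $\ell\le s\le L$. The base cases, in which $s/\ell$ is bounded, follow from Lemma A.2. In particular, $V_{\Lambda_L}(f)\le C\lambda^zW_\ell$.

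It remains to discard the boxes not contained in $R=\Lambda_{\kappa L}$. We may assume that $f$ depends only on $R\cup\partial R$ and that $E_Rf=0$. These boxes then contribute at most $C\kappa\lambda e^{-\kappa}\|f\|^2$ to $W_\ell$. By Lemma A.2, $\|f\|^2\le(\kappa\lambda)^C\sum_{b\subset R}V_b(f)$. So if $C_z$ is large, their contribution is at most $\lambda^{-3/2}\sum_{b\subset R}V_b(f)$. $\square$

*The pins.* Let $a$ be a large universal integer, fixed in Lemma A.1(c). At scale $r$, a *pin* is one of the vertical segments
$$\{4jr\}\times[(ia+1)r,\ ((i+2)a-1)r],\qquad i\equiv j\pmod 2 .$$
Thus the pins fill equally spaced columns, except for short gaps whose heights alternate from column to column. Let $\Pi$ be their union. Let $\Pi'=\Pi+(2r,0)$, whose segments we also call pins. Freezing either set makes correlations decay exponentially on scale $r$.

*The alternating chain.* For a finite set $D$ with a given boundary condition, let
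$$Q_D=E_{D\setminus\Pi}\,E_{D\setminus\Pi'}\,E_{D\setminus\Pi},\qquad\mathcal E_D(f)=V_{D\setminus\Pi}(f)+V_{D\setminus\Pi'}(f).$$
The kernel $Q_D$ is reversible and positive semidefinite, and it preserves increasing functions. The triangle inequality shows that $\langle f,(I-Q_D)f\rangle$ is within a factor $3$ of $\mathcal E_D(f)$. Hence, by the spectral theorem,
$$\|f-Q_D^Tf\|^2\le\langle f,(I-Q_D^T)f\rangle\le3T\mathcal E_D(f),\qquad\mathcal E_D(Q_D^Tf)\le3\|f\|^2/T.\tag{9}$$

We will also use the standard monotone coupling. If $D\subset D'$, then the chain in $D$ with minus boundary condition stays below the chain in $D'$, whatever the boundary condition on $D'$. Their stationary distributions are ordered in the same way. We write $\mu_D^\pm$ for the Gibbs measures in $D$ with constant boundary conditions.

The next lemma is proved in Section 4.

LEMMA 6. *Fix $\gamma>0$. Let $r$ be a multiple of $2n^{10}$ that is sufficiently large in terms of $n$, and let $Q$ be the alternating chain on the whole torus of side $N=8arn$. Let $\varphi$ be an increasing $[0,1]$-valued function of the spins in a square of side $o(N)$. If $T\ge n^{23/8+\gamma}$, then $\|Q^T\varphi-\mathbf E\varphi\|_1\to0$ as $n\to\infty$, uniformly in $\varphi$.*

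For the rest of this section, take $z,m,L,B,\Lambda$ as in Lemma 5. Put
$$\gamma=\tfrac14\big(z-\tfrac{23}8\big),\qquad n=\lceil m\log^3m\rceil,\qquad T_j=\lceil n^{23/8+j\gamma}\rceil\quad(j=1,2,3).$$
Let $r$ be the multiple of $2n^{10}$ nearest to $L/(m\log^2m)$. Then $N/L$ is of order $\log m$. We write $o(1)$ for a quantity that tends to zero when $L\to\infty$ and then $m\to\infty$. The convergence is uniform in the functions, sets and boundary conditions involved.

We first transfer Lemma 6 to domains with a boundary.

LEMMA 7. *Fix $\eta>0$. Suppose that $D\subset\Lambda$ contains the $\eta L$-neighborhood of $D_0$. Let $k$ be an increasing $[0,1]$-valued function of the spins in $D_0$. Under the Gibbs measure in $D$ with any boundary condition,*
$$\mathbf E\big(\mu^-_{D_0}(k)-Q_D^{T_2}k\big)_+=o(1).$$

PROOF. Let $\delta$ be the reciprocal of a large integer. Consider the neighborhoods of $D_0$ of radii $j\delta\eta L$, for $0\le j\le1/\delta$. The mean of $k$ under the minus measure increases with $j$. So two consecutive neighborhoods $D_1\subset D_2$ satisfy
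$$p:=\mu_{D_2}^-(k)\le\mu^-_{D_1}(k)+\delta .$$
Let $f=Q_{D_1}^{T_2}k$, computed with minus boundary condition. Let $Y$ be the decreasing event $\{f\le p+\delta\}$, which depends only on the spins in $D_1$.

We claim that the probability of $Y$ on the torus of Lemma 6 is bounded below. Call a set $U$ *admissible* if $D_1\subset U\subset D_2$ and all spins in $\partial U$ are minus. Cover $D_1$ by small squares and require a minus circuit closely surrounding each. By (S2) and the FKG inequality, an admissible set exists with probability at least $c(\delta,\eta)$.

Unions of admissible sets are admissible, so there is a largest one. The event that it equals $U$ depends only on the spins outside $U$. Given this event, the law in $U$ is therefore $\mu_U^-$. By the monotone coupling,
$$\mu_U^-(f)\le\mu_U^-(Q_U^{T_2}k)=\mu_U^-(k)\le p.$$
Markov's inequality gives $\mu_U^-(Y)\ge\delta/2$, which proves the claim.

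Now run the stationary minus chain $\sigma(t)$ in $D_1$ below the stationary chain $\omega(t)$ on the torus. Let $X=\{f\ge p+2\delta\}$. Lemma 6, applied to $1-\mathbf 1_Y$, gives
$$\mathbf P(\sigma(0)\in X,\ \sigma(T_1)\in Y)\ge\mathbf P(\sigma(0)\in X,\ \omega(T_1)\in Y)\ge c(\delta,\eta)\mu_{D_1}^-(X)-o(1).$$
On the first event, $f$ changes by at least $\delta$. By (9), this has probability $O(\delta^{-2}T_1/T_2)=o(1)$.

Hence $\mu_{D_1}^-(X)=o(1)$, and $\mu^-_{D_1}((f-p)_+)\le2\delta+o(1)$. The mean of $f$ is at least $p-\delta$, so $\mu_{D_1}^-((p-f)_+)\le3\delta+o(1)$. Finally, $Q_D^{T_2}k$ dominates $f$ in the monotone coupling, $p\ge\mu^-_{D_0}(k)$, and $\delta$ is arbitrary. $\square$

Next we show that the chain forgets the spins in $B$. Write $\operatorname{Cov}_U$ for covariance given the spins outside $U$.

LEMMA 8. *Fix any boundary condition on $\Lambda$. Let $k$ and $k'$ be increasing $[0,1]$-valued functions of the spins in $\Lambda_{L+1}$ and $\Lambda$, respectively, and let $F=Q_\Lambda^{T_3}k'$. Then $\mathbf E\operatorname{Cov}_B(k,F)=o(1)$.*

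PROOF. Write $\psi=\operatorname{Cov}_B(k,F)$, which lies in $[0,1]$ by the FKG inequality. By (9), $T_2\mathcal E_\Lambda(F)=o(1)$.

Let $\delta$ be the reciprocal of a large integer. By the pigeonhole principle, there is $s\in[5L,(6-\delta)L]$ such that
$$\mu^-_{\Lambda_{s+\delta L}}(k)\le\mu^-_{\Lambda_s}(k)+\delta.\tag{10}$$
Let $\mathcal C$ be the event that some set $D$ with $\Lambda_{s+\delta L/2}\subset D\subset\Lambda_{s+\delta L}$ has only minus spins on $\partial D$. As before, $\mathbf P(\mathcal C)\ge c(\delta)$. We estimate $\mathbf E[\psi\mathbf 1_{\mathcal C}]$ in two ways.

Let $O=\Lambda_{9L}\setminus\Lambda_{2L}$ and $O_0=\Lambda_{8L}\setminus\Lambda_{3L}$. Lemma A.1(a) gives $\mu^+_{O_0}(\mathcal C)\ge c\mathbf P(\mathcal C)$, where $c$ does not depend on $\delta$. So Lemma 7, with signs reversed, gives
$$\mathbf E\big(c\mathbf P(\mathcal C)-Q_O^{T_2}\mathbf 1_{\mathcal C}\big)_+=o(1).$$
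The operator $Q_O$ commutes with the contraction $F\mapsto\operatorname{Cov}_B(k,F)$, and $\mathcal E_O\le\mathcal E_\Lambda$. Hence $\|\psi-Q_O^{T_2}\psi\|=o(1)$. By reversibility,
$$\mathbf E[\psi\mathbf 1_{\mathcal C}]=\mathbf E[\psi\,Q_O^{T_2}\mathbf 1_{\mathcal C}]+o(1)\ge c\mathbf P(\mathcal C)\,\mathbf E\psi-o(1).\tag{11}$$

On $\mathcal C$, let $D$ be the largest set as above. Given $D$ and the spins outside it, the law in $D$ is $\mu_D^-$. Since $E_Bk$ and $E_BF$ are increasing, the FKG inequality gives
$$\mu_D^-(\psi)\le\operatorname{Cov}_D(k,F)\le\mu_D^-\big(|Q_D^{T_2}k-\mu_D^-(k)|\big)+\mu_D^-\big(|F-Q_D^{T_2}F|\big).$$
By (10) and Lemma 7 with $D_0=\Lambda_s$, the first term is at most $2\delta+o(1)$.

For the second term, note that $E_{\Lambda\setminus\Pi}F$ does not depend on the spins in $D\setminus\Pi$, and likewise for $\Pi'$. So the value of $\mathcal E_D(F)$ under $\mu_D^-$, integrated over $\mathcal C$, is at most $\mathcal E_\Lambda(F)$. By (9), the second term integrates to $o(1)$. Thus
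$$\mathbf E[\psi\mathbf 1_{\mathcal C}]\le2\delta\,\mathbf P(\mathcal C)+o(1).$$
Together with (11), this gives $\mathbf E\psi\le C\delta+o(1)$. $\square$

To pass from increasing functions to arbitrary ones, we smooth on scale $\varepsilon L$.

LEMMA 9. *Let $\Delta$ be $B$ or $\Lambda$. There are a contraction $R_\Delta$ commuting with $E_\Delta$, and an increasing $[0,1]$-valued function $k_\Delta$ of the spins in $\Delta\cup\partial\Delta$, such that for all $f$:*

(a) *$\|f-R_\Delta f\|^2+\|f-R_\Delta^*f\|^2\le C\sum_{b\in\mathcal B_{\varepsilon L}}V_{b\cap\Delta}(f)$, with $C$ universal;*

(b) *both functions $C_\varepsilon(E_\Delta f^2)^{1/2}k_\Delta\pm R_\Delta f$ are increasing in the spins in $\Delta$.*

PROOF. In this proof only, use pins of scale $r'=\lfloor\varepsilon'L\rfloor$, where $\varepsilon'$ is small in terms of $\varepsilon$. Let $W_1$ be the part of $\Pi$ at distance more than $r'$ from $\Delta^c$, and let $W_2=\Pi'\cap\Delta$. Put $R_\Delta=E_{\Delta\setminus W_2}E_{\Delta\setminus W_1}$.

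Part (a) follows from Lemma A.3, with $s=\varepsilon L/3$ and $W=W_1$ or $W_2$, once we verify its hypothesis. By Lemma A.1, it is enough to show that the relevant FK connection has probability tending to zero with $\varepsilon'$.

A connecting path contains a piece of diameter $s/4$ at distance at least $s/4$ from both of the sets that it joins. There are two cases.

- The piece stays within $2\sqrt{r's}$ of $\Delta^c$. It then crosses one of $C_\varepsilon$ rectangles of aspect ratio $c\sqrt{s/r'}$ in the long direction.
- The piece travels a distance $\sqrt{r's}/2$ among the pins, well away from $\Delta^c$.

By (S2) and the proof of Lemma A.1(c), each case has probability at most $(\varepsilon')^{-C}\exp(-c\sqrt{\varepsilon/\varepsilon'})$. This proves (a).

For (b), let $\nu_\sigma$ be the law of the spins in $W_1$ given those in $W_2\cup\Delta^c$. Put
$$k(\sigma)=\log\big(\nu_\sigma(\text{all plus})/\nu_\sigma(\text{all minus})\big).$$
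This function is increasing by (S1). By Lemma A.1(a), the measures $\nu_\sigma$ are within a factor $C_\varepsilon$ of each other, so $k$ has oscillation at most $C_\varepsilon$.

If $\sigma\le\sigma'$, then $\log(\nu_{\sigma'}/\nu_\sigma)$ is increasing, so its oscillation is $k(\sigma')-k(\sigma)$. If moreover $\sigma$ and $\sigma'$ agree outside $\Delta$, it follows that
$$|R_\Delta f(\sigma')-R_\Delta f(\sigma)|\le C_\varepsilon\big(k(\sigma')-k(\sigma)\big)E_\Delta|f|.$$
Rescale $k$ to obtain $k_\Delta$. $\square$

PROOF OF LEMMA 5. Fix the spins outside $\Lambda$ and assume that $f$ has mean zero, so that $\|f\|^2=V_\Lambda(f)$. Write $Q=Q_\Lambda^{T_3}$. Then
$$\|h_Bf\|\le\|f-R_B^*f\|+\|f-R_\Lambda f\|+\|f-Qf\|+\|h_BR_B^*QR_\Lambda f\|.$$
Lemma 9(a) bounds the first two terms.

For the third, $L/m$ is about $r\log^2m$. So Lemmas A.1(c) and A.3 give $\mathcal E_\Lambda(f)\le C\sum_{b\in\mathcal B_{L/m}}V_{b\cap\Lambda}(f)$. Now use (9) and $T_3=o(m^z)$.

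For the last term, note that if $k\pm\phi$ and $F\pm\phi'$ are all increasing, then the FKG inequality gives $|\operatorname{Cov}(\phi,\phi')|\le\operatorname{Cov}(k,F)$. Since $Q$ preserves increasing functions, Lemma 9(b) shows that for every $\phi$,
$$|\langle\phi,h_BR_B^*QR_\Lambda f\rangle|=|\mathbf E\operatorname{Cov}_B(R_B\phi,QR_\Lambda f)|\le C_\varepsilon^2\|f\|\,\mathbf E\big[(E_B\phi^2)^{1/2}\operatorname{Cov}_B(k_B,Qk_\Lambda)\big].$$
By Cauchy–Schwarz and Lemma 8, this is $o(1)\|f\|\|\phi\|$. $\square$

## 4. Translations.

It remains to prove Lemma 6. We work on its torus, which contains $O(n^2)$ pins. Put $K=\lceil\log^2n\rceil$, and let $\tau^\theta$ be horizontal translation by $\theta$.

For a pin $b$, let $\operatorname{osc}_bf$ be the oscillation of $f$ as the spins in $b$ vary with all other spins fixed. Define the *total influence* $\mathcal I(f)=\sum_b\mathbf E\operatorname{osc}_bf$.

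LEMMA 10. *If $f$ is a $[0,1]$-valued function of the spins in $\Pi'$, or of the spins in $\Pi$, then*
$$\|f-\tau^{r/2}f\|_1\le n^{o(1)}\mathcal I(f)+Cn^{-5}.$$

PROOF OF LEMMA 6. Let $f_0=\varphi$. Obtain $f_1,f_2,\dots$ by taking conditional expectations given $\sigma_\Pi$ and $\sigma_{\Pi'}$ alternately. These functions are increasing, and $Q^T\varphi=f_{2T+1}$.

For each pin $b$ of $\Pi\cup\Pi'$, let $k_b$ be the log odds of all plus against all minus on $b$, given the spins on all the other pins. It is increasing, and by Lemma A.1(a) its oscillation is bounded. By Lemma A.1(c), it is within $n^{-10}$ of a function of the spins at distance at most $Kr$ from $b$.

Suppose that $b$ and $b'$ are at distance $dr$. Condition on the spins outside disjoint boxes of radius about $dr/4$ around them, and apply Lemma A.1(b) in each box. This gives $|\operatorname{Cov}(k_b,k_{b'})|\le C(K/d)^{1/4}$. So the sum $M=\sum_bk_b$ has standard deviation at most $n^{15/8+o(1)}$.

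Suppose that $f_t$ is a function of $X=\sigma_{\Pi'}$ and that $f_{t+1}=\mathbf E(f_t\mid Y)$, where $Y=\sigma_\Pi$. (The other case is symmetric.) Fix a value $y$ of $Y$ and a pin $b\subset\Pi$. Let $y^\pm$ be $y$ with $b$ set to $\pm$, and let $D_\pm(X)$ be the density of the law of $X$ given $y^\pm$ with respect to its law given $y$.

By (S1), both $\log D_+$ and $-\log D_-$ are increasing. Their sum is $k_b$ plus a constant. Since $D_\pm\le C$, the function $Ck_b-(D_+-D_-)$ is increasing in $X$. The FKG inequality gives
$$\operatorname{osc}_bf_{t+1}(y)=\operatorname{Cov}(f_t,D_+-D_-\mid y)\le C\operatorname{Cov}(f_t,k_b\mid y).$$
The remaining terms of $M$ have nonnegative conditional covariance with $f_t$. So for all $t\ge1$,
$$\mathcal I(f_{t+1})\le C\,\mathbf E\operatorname{Cov}(f_t,M\mid Y)=C\langle f_t-f_{t+1},M\rangle .$$

The right-hand side telescopes. Hence some $t$ with $2\le t\le T+1$ has
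$$\mathcal I(f_t)\le n^{15/8+o(1)}/T\le n^{-1-\gamma+o(1)}.$$
Applying Lemma 10 at most $O(n)$ times, we see that $f_t$ is within $o(1)$ in $L^1$ of each of its horizontal translates by a multiple of $8r$.

These translations preserve $\Pi$ and $\Pi'$, so they commute with our conditional expectations. It follows that $\|f_t-\mathbf E\varphi\|_1\le o(1)+\|\bar\varphi-\mathbf E\varphi\|$, where $\bar\varphi$ is the average of the corresponding translates of $\varphi$. Since $\varphi$ depends on a square of side $o(N)$, Lemma A.1(b) gives $\operatorname{Var}(\bar\varphi)=o(1)$. Further conditioning can only decrease $\|f_t-\mathbf E\varphi\|_1$. $\square$

To prove Lemma 10, we slide $\Pi'$ while holding $\Pi$ fixed. Let $p_\theta(x\mid y)$ be the probability that $\Pi'+(\theta,0)$ carries the spins $x$, given that $\Pi$ carries $y$.

LEMMA 11. *Let $0\le\theta<\theta'\le r/2$ be integers with $\theta'-\theta=r/(2n^{10})$. Uniformly in $x$ and $y$,*
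$$\log\frac{p_{\theta'}(x\mid y)}{p_\theta(x\mid y)}=\sum_is_i(x,y)+O(n^{-20}).$$
*Here $i$ ranges over the pins of $\Pi'$, the function $s_i$ depends only on the pins within distance $3Kr$ of $i$, and $|s_i|\le n^{-10+o(1)}$.*

PROOF. A *pattern* is an assignment of spins to finitely many pins of $\Pi\cup\Pi'$. Let $\nu$ be the Gibbs measure on the cylinder $\mathbf Z\times(\mathbf Z/N\mathbf Z)$. For integers $|\theta|\le r$, let $Z(\theta)$ be the $\nu$-probability of the pattern after its pins in $\Pi'$ are shifted by $\theta$.

*Step* 1: *a crude bound.* Under $\nu$, the columns form a stationary reversible Markov chain. Its transition operator $\mathsf T$ is similar to a positive multiple of the Ising transfer matrix, which is positive definite. So $0<\mathsf T\le I$.

Suppose that the pattern has $q$ pins, of which $q_j$ lie in the $j$th column of $\Pi\cup\Pi'$. Let $G_j$ be the event that this column agrees with the pattern, and put $\mathsf A_j=\mathsf T^{r/2}\mathbf 1_{G_j}\mathsf T^{r/2}$. Numbering the columns from one in $\Pi$, we have
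$$Z(\theta)=\langle1,\ \mathsf A_0\mathsf T^{r+\theta}\mathsf A_1\mathsf T^{r-\theta}\mathsf A_2\cdots1\rangle .$$
This formula extends $Z$ to an entire function.

The norm of $\mathsf A_j$ is at most the largest conditional probability of $G_j$ given the two columns at distance $r/2$. So Lemma A.1(a) gives $\|\mathsf A_j\|\le C^{q_j}\nu(G_j)$. The same lemma gives $Z(\theta)\ge C^{-q}\prod_j\nu(G_j)$. Therefore, for every integer $|\theta|\le r$,
$$|Z(\zeta)|\le C^qZ(\theta)\quad\text{if }|\operatorname{Re}\zeta|\le r,\qquad|Z'(\zeta)|\le C^qZ(\theta)/r\quad\text{if }|\operatorname{Re}\zeta|\le\tfrac34r,\tag{12}$$
the second bound coming from Cauchy's estimate. In particular, $\log Z$ is Lipschitz with constant $C^q/r$ on the integers $|\theta|\le\frac34r$.

*Step* 2: *factorization.* Let $k$ be large. Suppose that the pattern includes every pin of $\Pi$ within distance $3kr$ of one of its pins in $\Pi'$. Order the latter pins. For each such pin $i$, restrict the pattern to

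- the pins $j\le i$ of $\Pi'$ within distance $kr$ of $i$, and
- the pins of $\Pi$ within distance $3kr$ of $i$.

Let $Z_i(\theta)$ be the probability of this smaller pattern, which has $O(k^2)$ pins. Let $\tilde Z_i(\theta)$ be the same with pin $i$ omitted.

Expand $Z(\theta)$ by the chain rule, revealing $\Pi$ first. By Lemma A.1(c), altering the conditioning beyond distance $kr$ changes the $i$th conditional probability by a factor $1+O(e^{-ck})$. Hence
$$Z(\theta)=Z_*\exp\big(O(qe^{-ck})\big)\prod_iZ_i(\theta)/\tilde Z_i(\theta),\tag{13}$$
where $Z_*$ does not depend on $\theta$.

By the Markov property, the same formula holds for $p_\theta(x\mid y)$ on the torus, with $k=K$. We take $s_i$ to be the increment of $\log(Z_i/\tilde Z_i)$ from $\theta$ to $\theta'$. It remains to show that if $Z$ is one of these functions $Z_i,\tilde Z_i$, then
$$|\log Z(\theta+1)-\log Z(\theta)|\le n^{o(1)}/r\qquad\text{for }0\le\theta\le r/2.\tag{14}$$

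*Step* 3: *improving the crude bound.* Such a $Z$ has $q=O(K^2)$ pins. Apply (13) to it with $k=\lceil C\log K\rceil$, and use the crude Lipschitz bound on each factor. For integers $|\theta_1|\le\frac34r$, this gives
$$|\log Z(\theta_1)-\log Z(\theta)|\le CK^2\big(C^{k^2}|\theta_1-\theta|/r+e^{-ck}\big).$$
The right-hand side is at most $1$ when $|\theta_1-\theta|\le R$, where $R=r\exp(-C\log^2K)\le r/4$.

Consider $\Phi(\zeta)=Z(\theta+\zeta)/Z(\theta)$ on the disc $|\zeta|\le R$. By (12), $|\Phi|\le e^{CK^2}$ there. On the real diameter $|\Phi|\le3$: it is at most $e$ at the integers, and $|\Phi'|\le e^{CK^2}/r$ with $r$ large in terms of $n$.

In either half disc, the harmonic measure of the semicircle is $O(K^{-2})$ from points with $|\zeta|\le R/K^2$. Since $\log|\Phi|$ is subharmonic, $|\Phi|\le C$ at these points. Cauchy's estimate now gives $|\Phi(1)-1|\le CK^2/R=n^{o(1)}/r$, which proves (14). $\square$

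PROOF OF LEMMA 10. By translation, we may assume that $f$ depends on $\Pi'$. Both $\|f-\tau^{r/2}f\|_1$ and $\mathcal I(f)$ are integrals of the same quantities over the level sets of $f$. So we may also assume that $f$ is an indicator.

Let $f_\theta=\tau^\theta f$ and $F_\theta=\mathbf E(f_\theta\mid Y)$, where $Y=\sigma_\Pi$. For indicators, $\|h_Uf_\theta\|_1=2V_U(f_\theta)$. A box of $\mathcal B_{r/2}$ meets at most one pin of $\Pi'+(\theta,0)$, so $\sum_{b\in\mathcal B_{r/2}}V_b(f_\theta)\le C\mathcal I(f)$. By Lemma A.2,
$$\sum_\Delta\|h_\Delta f_\theta\|_1\le K^C\mathcal I(f)\tag{15}$$
for any family of squares $\Delta$ of side $O(Kr)$ that overlap $O(K^2)$ times. In particular, Lemmas A.1(c) and A.3 give $\|f_\theta-F_\theta\|_1\le K^C\mathcal I(f)$. So it is enough to bound $\|F_{r/2}-F_0\|_1$.

Take $\theta,\theta'$ as in Lemma 11. Then $p_{\theta'}/p_\theta=1+\sum s_i+O(n^{-15})$. This ratio has conditional mean $1$ given $Y$, so
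$$F_{\theta'}-F_\theta=\sum_i\operatorname{Cov}(f_\theta,s_i\mid Y)+O(n^{-15}).$$

Let $\Delta_i$ be a square of radius $5Kr$ around pin $i$, and put $g_i=E_{\Delta_i\setminus\Pi}f_\theta$. Given $Y$, this function depends only on the spins outside $\Delta_i$. So Lemma A.1(c) gives $|\operatorname{Cov}(g_i,s_i\mid Y)|\le n^{-20}$. Also
$$\mathbf E|\operatorname{Cov}(f_\theta-g_i,s_i\mid Y)|\le2\|s_i\|_\infty\|h_{\Delta_i}f_\theta\|_1 .$$
By (15), $\|F_{\theta'}-F_\theta\|_1\le n^{-10+o(1)}\mathcal I(f)+Cn^{-15}$. Summing over the $n^{10}$ steps from $0$ to $r/2$ completes the proof. $\square$

## APPENDIX

We use four known facts. See [5] for the FK (random-cluster) representation.

(S1) The FKG lattice condition holds for the Ising measure, and for all its marginals and conditional distributions. Thus increasing functions are positively correlated, and for $\alpha\le\alpha'$ the ratio $\mu(\sigma_U=\alpha',\sigma_V=\omega)/\mu(\sigma_U=\alpha,\sigma_V=\omega)$ increases with $\omega$.

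(S2) ([4], Theorem 1.) In the critical FK-Ising model, a rectangle of bounded aspect ratio is crossed with probability bounded away from $0$ and $1$, uniformly in its size and boundary condition. In particular, an annulus of fixed shape contains a dual circuit with probability bounded below. The same holds for a circuit of minus spins under $\mu$, and by Lemma A.1(a) below it holds under any boundary condition at a comparable distance.

(S3) In the plane and on tori, $\mathbf E\sigma_x\sigma_y$ is of order $(1+|x-y|)^{-1/4}$. Under any boundary condition, an open FK path crosses $\Lambda_S\setminus\Lambda_s$ with probability at most $C(s/S)^{1/8}$. These are the standard consequences of the two-point asymptotics [12] and (S2); see [4].

(S4) ([3], Theorem 1.1.) In a ferromagnetic Ising model on a finite graph with arbitrary external fields, $\mathbf E(\sigma_u\mid\sigma_v=1)-\mathbf E(\sigma_u\mid\sigma_v=-1)$ is at most its value at zero field.

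Let $U,V,W$ be disjoint, and let $\pi$ be the law of $(\sigma_U,\sigma_V)$ given $\sigma_W$. Say that $U$ and $V$ are *$\rho$-independent given $W$* if
$$\pi(\alpha,\omega)\pi(\alpha',\omega')\le\rho\,\pi(\alpha,\omega')\pi(\alpha',\omega)$$
for all values of the arguments and of $\sigma_W$. The conditional laws of $\sigma_U$ given different values of $\sigma_V$ are then within a factor $\rho$ of each other. Also, $\pi$ is at least $1/\rho$ times the product of its marginals. So a function of $\sigma_U$ and a function of $\sigma_V$ have correlation at most $1-1/\rho$.

LEMMA A.1. *Delete $W$, contract $U$ and $V$ to two vertices, and let $p$ be the FK probability that these vertices are connected. Then $U$ and $V$ are $\rho$-independent given $W$, with $\rho=((1+p)/(1-p))^4$. In particular:*

(a) *If $U$ is covered by $q$ squares of side $r$ and $\operatorname{dist}(U,V)\ge r/2$, then $\rho\le C^q$.*

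(b) *If $U\subset\Lambda_s$, $V\subset\Lambda_S^c$ and $S\ge2s$, then $\rho\le1+C(s/S)^{1/8}$.*

(c) *Suppose that $U$ is covered by $q$ squares of side $r$ and $\operatorname{dist}(U,V)\ge kr$. Suppose also that $U\cup V\cup W$ contains all points of $\Pi$ within distance $kr$ of $U$. Then $p\le Cqe^{-ck}$. The same holds with $\Pi'$ in place of $\Pi$.*

PROOF. By taking limits, we may assume that the graph is finite. Let
$$d(\alpha,\omega)=\log\frac{\pi(\alpha,\omega)\pi(-,-)}{\pi(\alpha,-)\pi(-,\omega)}.$$
By (S1), $0\le d\le d(+,+)$. So every cross ratio is at most $e^{2d(+,+)}$.

Write $d(+,+)=4J$. Then $J$ is the effective coupling between the two vertices of the contracted model, in which $W$ acts as an external field. Add a field at one of these vertices that cancels its effective field. Then (S4) reads $2\tanh J\le2p$, which is the first claim.

For (a), dual circuits in $O(q)$ small annuli, disjoint from $U$ and $V$, separate $U$ from $V$. By (S2) and the FKG inequality, $1-p\ge c^q$. (If $r$ is bounded, close all the edges leaving $U$ instead.) Part (b) follows from (S3).

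For (c), note that the pins have no gaps at heights between $(ia+1)r$ and $((i+1)a-1)r$, and that neighboring columns have their gaps at different heights. So a path of diameter $2ar$ that avoids $\Pi$ must cross a channel of width $4r$ and height $(a-2)r$ vertically. By (S2), a given channel is crossed with probability at most $e^{-ca}$ under any boundary condition.

Tile the plane by squares of side $2ar$, and call a tile *bad* if such an open path starts in it. A tile away from $U\cup V$ is bad with probability at most $Cae^{-ca}$, given all edges farther than $4ar$ from it. A connection from $U$ to $V$ produces a chain of at least $ck/a-C$ such bad tiles, starting near $U$. If $a$ is a large enough constant, counting these chains gives (c). $\square$

The next lemma is the block form of the theorem of Lubetzky and Sly [11], and the proof follows theirs.

LEMMA A.2. *If $\Delta$ is a square of side at most $Ks$, where $K\ge2$, then*
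$$V_\Delta(f)\le K^C\sum_{b\in\mathcal B_s}V_{b\cap\Delta}(f).$$
*If $\Delta$ is a union of boxes of $\mathcal B_s$, the sum may be restricted to $b\subset\Delta$. On a torus of side $Ks$, $\operatorname{Var}(f)$ is at most $K^C\sum V_b(f)$, summed over a family of at most $K^C$ boxes of radius $s$.*

PROOF. Cover a rectangle $R$ by two rectangles $R_1,R_2$, each occupying two thirds of its longer side. By Lemma A.1(a), functions of the spins in $R\setminus R_1$ and in $R\setminus R_2$ have correlation at most $1-c$, given the spins outside $R$. Hence $V_R\le C(V_{R_1}+V_{R_2})$. The same argument splits a torus into two cylinders, and a cylinder into two rectangles. After $O(\log K)$ rounds, every piece has diameter at most $s$. $\square$

The following is a version of the martingale decomposition of Lu and Yau [10].

LEMMA A.3. *Cut a square or torus $\Delta$ into $q$ cells $e$ of diameter at most $s$. Let $e^+$ be the set of points of $\Delta$ within distance $s$ of $e$. Suppose that $e\setminus W'$ and $\Delta\setminus(e^+\cup W')$ are $(1+\frac1{2q})$-independent given $W'$, for every cell $e$ and every $W'\supset W\cup\Delta^c$. Then $V_{\Delta\setminus W}(f)\le4\sum_eV_{e^+}(f)$.*

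PROOF. Let $g=h_{\Delta\setminus W}f$. Starting from $W\cup\Delta^c$, reveal the cells $e_1,\dots,e_q$ in order. Let $D_i$ be the $i$th martingale difference operator, and let $U_i$ be the part of $e_i^+$ not revealed before step $i$. Then
$$\|D_ig\|\le\|h_{U_i}g\|+\|D_iE_{U_i}g\|\le V_{e_i^+}(f)^{1/2}+\frac{\|g\|}{2q}.$$
Squaring and summing gives $\|g\|^2\le2\sum_eV_{e^+}(f)+\frac12\|g\|^2$. $\square$

The last lemma is the familiar moving particle estimate (cf. [1, 10]). We include a proof for completeness.

LEMMA A.4. *If $\Gamma$ is a path from $x$ to $y$ with at most one turn, then*
$$\|\nabla_{xy}f\|^2\le C|\Gamma|\sum_{e\in\Gamma}\|\nabla_ef\|^2 .$$
*Consequently, $\sum_{x,y\in\Delta}\|\nabla_{xy}f\|^2\le Cs^4\mathcal K_\Delta(f)$ for every square $\Delta$ of side $s$.*

PROOF. We first prove the bound with $|\Gamma|^3$ in place of $|\Gamma|$. Suppose that $x$ is occupied and $y$ is vacant. Move the particle through the successive vacant sites of $\Gamma$, making each jump by walking the next hole backward. This uses each edge once. Every intermediate configuration differs from $\sigma$ at no more than four sites, so its weight is comparable to that of $\sigma$. Given the edge in use, it arises from $O(|\Gamma|^2)$ starting configurations. Cauchy–Schwarz gives the weaker bound.

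Now consider every second interior site $v$ of $\Gamma$. Given $\sigma$, mark these sites independently, $v$ being marked with probability $c_0/(2\mu(\sigma_v\mid\text{other spins}))$. Regard $x$ and $y$ as marked too. The joint weight of $\sigma$ and the marks does not depend on the spins at marked interior sites. So permuting the marked spins changes it by a bounded factor.

Write the exchange of $x$ and $y$ as a product of at most $2|\Gamma|$ exchanges of consecutive marked sites. Given $\sigma$, two sites at distance $d$ along $\Gamma$ are consecutive marks with probability at most $Ce^{-cd}$. Hence
$$\|\nabla_{xy}f\|^2\le C|\Gamma|\sum_{v,v'\in\Gamma}e^{-c\,d(v,v')}\|\nabla_{vv'}f\|^2 .$$
Applying the weaker bound to each term proves the first claim. For the second, each path has length at most $2s$, and each edge lies on $O(s^3)$ of the paths. $\square$

## REFERENCES

[1] CANCRINI, N. and MARTINELLI, F. (2000). On the spectral gap of Kawasaki dynamics under a mixing condition revisited. *J. Math. Phys.* **41** 1391–1423.

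[2] DIACONIS, P. and SALOFF-COSTE, L. (1993). Comparison theorems for reversible Markov chains. *Ann. Appl. Probab.* **3** 696–730.

[3] DING, J., SONG, J. and SUN, R. (2023). A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* **186** 477–492.

[4] DUMINIL-COPIN, H., HONGLER, C. and NOLIN, P. (2011). Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. *Comm. Pure Appl. Math.* **64** 1165–1198.

[5] GRIMMETT, G. (2006). *The Random-Cluster Model.* Springer, Berlin.

[6] HALPERIN, B. I., HOHENBERG, P. C. and MA, S.-K. (1974). Renormalization-group methods for critical dynamics I. *Phys. Rev. B* **10** 139–153.

[7] HOHENBERG, P. C. and HALPERIN, B. I. (1977). Theory of dynamic critical phenomena. *Rev. Modern Phys.* **49** 435–479.

[8] KAWASAKI, K. (1966). Diffusion constants near the critical point for time-dependent Ising models I. *Phys. Rev.* **145** 224–230.

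[9] KNABE, S. (1988). Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. *J. Statist. Phys.* **52** 627–638.

[10] LU, S. and YAU, H.-T. (1993). Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* **156** 399–433.

[11] LUBETZKY, E. and SLY, A. (2012). Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* **313** 815–836.

[12] MCCOY, B. M. and WU, T. T. (1973). *The Two-Dimensional Ising Model.* Harvard Univ. Press.

[13] MORRIS, B. (2006). Spectral gap for the zero range process with constant rate. *Ann. Probab.* **34** 1645–1664.

[14] NIGHTINGALE, M. P. and BLÖTE, H. W. J. (1996). Dynamic exponent of the two-dimensional Ising model and Monte Carlo computation of the subdominant eigenvalue of the stochastic matrix. *Phys. Rev. Lett.* **76** 4548–4551.

[15] YALABIK, M. C. and GUNTON, J. D. (1982). Monte Carlo renormalization-group studies of kinetic Ising models. *Phys. Rev. B* **25** 534–537.
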